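\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Generic Positive Entropy for Convex Billiards]{Generic Positive Entropy for Convex Billiards in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a billiard table in $\R^d$, $d\ge2$, bounded by a closed $C^r$ hypersurface of positive curvature, where $2\le r\le\infty$. We show that for $K$ in an open dense set of such tables, with the $C^r$ topology, the billiard map has a transverse homoclinic orbit, and hence positive topological entropy. Our perturbations are polynomial and can be made small in any norm, so density also holds among real-analytic tables. Each table in this set has a neighborhood in the Hausdorff metric on which the entropy is bounded away from zero and the number of billiard paths between any two points grows exponentially. This extends a theorem of Bessa, Del Magno, Lopes Dias, Gaiv\~ao, and Torres \cite{BDLGT}, who obtained density in the $C^2$ topology.
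\end{abstract}

\maketitle

\section{Introduction}

By a \textit{table} we mean a strictly convex body $K\subset\R^d$, $d\ge2$, with $C^1$ boundary. A ray of light that travels inside $K$ and is reflected by $\partial K$ traces a \textit{billiard path}, and the \textit{billiard map} $T$ sends each chord of such a path to the next one. For $2\le r\le\infty$, let $\T_r$ be the space of tables whose boundary is $C^r$ and has positive principal curvatures, with the $C^r$ topology. The billiard in an ellipsoid is completely integrable. In contrast, a transverse homoclinic orbit produces a horseshoe, and with it positive topological entropy and exponentially many periodic orbits. We ask whether the second behavior is typical in $\T_r$.

For plane tables the answer is known to be yes. J. Cheng \cite{Che} obtained generic positive entropy by a variational argument. Z. Xia and P. Zhang \cite{XZ} showed that for a generic smooth table every hyperbolic periodic orbit has a homoclinic orbit, and generic analytic tables were recently treated by Baldom\'a, Florio, Leguil, and Seara \cite{BFLS}. In the plane $T$ is a twist map of an annulus, and one can use the ordering of orbits and the topology of surfaces.

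For $d\ge3$ less is known. Homoclinic orbits of perturbed ellipsoids were studied in \cite{DFR,BDR}. A. Clarke and D. Turaev \cite{CT} found unstable dynamics near the boundary under the assumption that the geodesic flow of $\partial K$ has a transverse homoclinic orbit. This assumption holds densely for surfaces in $\R^3$ \cite{Cla}, but as far as we know its $C^\infty$ density is open in higher dimensions. The best general result that we know of is due to Bessa, Del Magno, Lopes Dias, Gaiv\~ao, and Torres \cite{BDLGT}: in every dimension, the smooth tables with a horseshoe contain a set that is open and dense \textit{in the $C^2$ topology}. Their proof, like that of G. Contreras \cite{Con} for geodesic flows, uses a version of Franks' lemma, whose perturbations are small only in $C^2$. To our knowledge, density in any finer topology has remained open in general, and in particular for $d\ge4$.

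We prove density in all of these topologies and in every dimension. More precisely, there is a $C^2$ open set $\mathcal H\subset\T_2$ of tables with a transverse homoclinic orbit such that every $K\in\T_2$ is carried into $\mathcal H$ by a map $\id+P$, where $P$ is a polynomial map that is as small as we like in any prescribed norm. Thus $\mathcal H\cap\T_r$ is open and dense in $\T_r$ for $2\le r\le\infty$, and $\mathcal H$ is dense among analytic tables. We also show that the resulting chaos survives perturbations that are small only in the Hausdorff metric. All tables sufficiently close in this metric to a given member of $\mathcal H$ have entropy at least some $\lambda>0$. For every large $m$ they have at least $e^{\lambda m}$ points of period $m$, and \textit{every} pair of their points is joined by at least $e^{\lambda m}$ billiard paths with at most $m$ reflections. (See Theorem \ref{thm:main}.) For comparison, the topological lower bounds for such counts in \cite{Far,FT} grow only linearly with the number of reflections.

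Our starting point is the work of T. Dauer and M. Gerber \cite{DG} on finite blocking in plane tables. They obtain billiard paths as polygons of maximal length, control a path by changing the table at a vertex that the path visits only once, and use a nondegeneracy condition to make the path persist. We apply this scheme to an infinite polygon asymptotic to the diameter of $K$. Several other ingredients are adapted from known methods. Minimizing connecting orbits and their gluing are standard in Aubry--Mather theory and in the variational study of homoclinics \cite{Mat,Ser,CP}. The use of concavity to obtain generic properties of minimizers goes back to Ma\~n\'e \cite{Man}; see also \cite{BC}. The proofs below are self-contained apart from basic facts of hyperbolic dynamics.

\section{Outline of the Approach}

Let $D$ be the diameter of a table $K$, and suppose that it is attained by only one pair of points $A,B$. We then say that $K$ has a \textit{unique diameter}. Put $a_i=A$ for even $i$ and $a_i=B$ for odd $i$. The sequence $\mathbf a=(a_i)_{i\in\Z}$ is a billiard path of period two. The \textit{deficit} of a segment, and that of a sequence $\mathbf x=(x_i)_{i\in\Z}$ in $\partial K$, are
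\[
c(x,y)=D-|x-y|\ge0,\qquad \Phi(\mathbf x)=\sum_{i\in\Z}c(x_i,x_{i+1}).
\]
The only sequences with zero deficit are $(a_i)$ and $(a_{i+1})$. We consider the sequences that pass from the first of these to the second.

\begin{defn}
A \textit{switch} is a sequence $\mathbf x$ in $\partial K$ such that $\Phi(\mathbf x)<\infty$,
\[
\lim_{i\to-\infty}|x_i-a_i|=0,\quad\text{and}\quad \lim_{i\to+\infty}|x_i-a_{i+1}|=0.
\]
A switch is \textit{maximal} if it minimizes $\Phi$ among all switches. A maximal switch $\mathbf z$ is \textit{isolated} if, for some $\rho>0$, no other maximal switch $\mathbf x$ satisfies $\sup_i|x_i-z_i|\le\rho$.
\end{defn}

In Lemma \ref{lem:switch} we show that a maximal switch exists, that it is a billiard path, and that it never visits a vertex twice. Thus the diameter always has a homoclinic orbit, and no closing or connecting lemma is needed.

In Section 4 we make this orbit transverse. An affine contraction makes the diameter unique and hyperbolic. We then deform the table by polynomial maps that fix $A$ and $B$. The least deficit of a switch is a concave function of the parameters, so it is twice differentiable in each parameter almost everywhere. At such a parameter value, a Jacobi field that decays along a maximal switch is annihilated by the linear form associated with each polynomial deformation, and hence with each smooth deformation. Tilting the boundary at a single vertex then shows that the field is zero (Proposition \ref{prop:perturb}).

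In Section 5 we concatenate copies of an isolated maximal switch in an arbitrary pattern, and we maximize length among the nearby polygons. We prove that the maximizer is a billiard path by comparing lengths over a bounded number of chords. Such comparisons survive perturbations that are small in the Hausdorff metric. Section 6 combines the two parts.

\section{Notation and Preliminaries}

Let $K$ be a table. For a polygonal path with vertices $x_i$, no two consecutive ones being equal, we write
\[
u_i=\frac{x_{i+1}-x_i}{|x_{i+1}-x_i|},\qquad \nu_i=u_{i-1}-u_i .
\]
The reflection law at $x_i\in\partial K$ says that $\nu_i$ is normal to $\partial K$. Equivalently, $x_i$ is a critical point of $|x_{i-1}-x|+|x-x_{i+1}|$ on $\partial K$. By strict convexity, $\nu_i\ne0$. A billiard path from $X\in K$ to $Y\in K$ is a polygonal path from $X$ to $Y$ whose other vertices lie on $\partial K$ and obey this law.

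The billiard map $T(x_0,x_1)=(x_1,x_2)$ is a homeomorphism of the space of pairs of distinct points of $\partial K$. In particular, a bi-infinite billiard path is determined by any two consecutive vertices. We define $h(K)$ to be the supremum of the topological entropies of $T$ on its compact invariant sets. Two tables are $C^r$ close if their boundaries have $C^r$ close parametrizations by the sphere. For $K\in\T_2$ the map $T$ is a $C^1$ diffeomorphism, and on compact sets it depends continuously in the $C^1$ topology on $K\in\T_2$.

The following lemma is the classical observation used in \cite[Lemma 3.1]{DG}.

\begin{lem}\label{lem:max}
Let $X,Y\in K$. If $x\in\partial K$ maximizes $|X-x|+|x-Y|$ on $\partial K$, then $x\notin\{X,Y\}$ and the path $X,x,Y$ obeys the reflection law at $x$.
\end{lem}

\begin{proof}
At $X$ and at $Y$ the function equals $|X-Y|$, and it is larger at every point off the segment $XY$. So $x\notin\{X,Y\}$, the function is differentiable at $x$, and $x$ is a critical point.
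\end{proof}

Suppose now that $K$ has a unique diameter. By compactness, for every $s>0$ there is $\delta(s)>0$ such that for $x,y\in\partial K$,
\begin{equation}\label{eq:delta}
c(x,y)<\delta(s)\ \Longrightarrow\ |x-A|,|y-B|<s\ \text{ or }\ |x-B|,|y-A|<s .
\end{equation}
If $s<D/2$, then along a run of consecutive chords with deficit less than $\delta(s)$, the vertices stay within $s$ of just one of the sequences $(a_i)$, $(a_{i+1})$. Hence a sequence of finite deficit is asymptotic, at each of its two ends, to one of these sequences. We will often use the fact that $c$ is $1$-Lipschitz in each variable.

\begin{lem}\label{lem:switch}
A table with a unique diameter has a maximal switch. Every maximal switch is a billiard path, and its vertices are pairwise distinct.
\end{lem}

\begin{proof}
The sequence equal to $a_i$ for $i\le0$ and to $a_{i+1}$ for $i>0$ is a switch. Let $\beta$ be the infimum of $\Phi$ over all switches, and choose switches $\mathbf x^k$ with $\Phi(\mathbf x^k)\to\beta$. Put $\delta=\delta(D/4)$. Every switch has a first chord with deficit at least $\delta$. After shifting indices by even integers, we may assume that for $\mathbf x^k$ this chord is $(x^k_0,x^k_1)$ or $(x^k_1,x^k_2)$. Then $|x^k_i-a_i|<D/4$ for $i\le0$. Pass to a subsequence that converges pointwise to a sequence $\mathbf z$. Then $\Phi(\mathbf z)\le\beta$, and $\mathbf z$ is asymptotic to $(a_i)$ at $-\infty$.

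Suppose that $\mathbf z$ is also asymptotic to $(a_i)$ at $+\infty$, and choose $m\ge2$ with $|z_m-a_m|<\delta/2$. For large $k$, replacing $x^k_i$ by $a_i$ for all $i<m$ gives a switch with deficit at most $\Phi(\mathbf x^k)-\delta/2$. This contradicts the definition of $\beta$. Therefore $\mathbf z$ is a maximal switch.

Now let $\mathbf z$ be any maximal switch. Moving one vertex of a switch gives another switch, so $\mathbf z$ is a billiard path by Lemma \ref{lem:max}. Suppose that $z_i=z_j$ with $i<j$. Traversing the loop from $z_i$ to $z_j$ backward gives another maximal switch. This is a billiard path with the same past as $\mathbf z$, so it equals $\mathbf z$. Thus $z_l=z_{i+j-l}$ for $i\le l\le j$. Both sides of this identity are billiard paths, so it holds for all $l\in\Z$. If $i+j$ is odd, two consecutive vertices coincide, which is impossible. If $i+j$ is even, then $|z_l-a_l|\to0$ as $l\to+\infty$, and $\mathbf z$ is not a switch.
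\end{proof}

Finally, let $K\in\T_2$, and let $\mathbf z$ be a bi-infinite billiard path whose chords have lengths bounded away from zero. This includes $\mathbf a$ and every maximal switch. We denote by $H$ the second variation of minus the length at $\mathbf z$. It is a symmetric bilinear form on finitely supported sequences $\xi=(\xi_i)$ with $\xi_i\in T_{z_i}\partial K$. It is block tridiagonal with bounded blocks, so it extends continuously to $\ell^2$. The block that couples $\xi_i$ and $\xi_{i+1}$ is
\[
\frac{\langle\xi_i,\xi_{i+1}\rangle-\langle\xi_i,u_i\rangle\langle\xi_{i+1},u_i\rangle}{|z_{i+1}-z_i|}.
\]
This pairing is nondegenerate, because $u_i$ is transverse to both tangent spaces.

A \textit{Jacobi field} is a sequence $\xi$ such that $H(\xi,\eta)=0$ for all finitely supported $\eta$. This is the linearized reflection law, $DT(\xi_{i-1},\xi_i)=(\xi_i,\xi_{i+1})$. A Jacobi field with two consecutive zero terms vanishes identically.

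\section{Nondegeneracy Condition for Switches}

In this section all tables belong to $\T_2$. Given a pair $A,B$ that attains the diameter, we write $\sigma(x)=\min\{|x-A|,|x-B|\}$.

\begin{defn}
The diameter $AB$ is \textit{dominant} if there is $\mu>0$ such that
\begin{equation}\label{eq:dom}
c(x,y)\ge\mu\big(\sigma(x)^2+\sigma(y)^2\big)\qquad\text{for all }x,y\in\partial K.
\end{equation}
A maximal switch is \textit{nondegenerate} if it has no nonzero Jacobi field in $\ell^2$.
\end{defn}

A dominant diameter is unique, and \eqref{eq:dom} implies that $\sum_i\sigma(x_i)^2<\infty$ for every switch $\mathbf x$.

\begin{lem}\label{lem:contract}
Let $A,B$ attain the diameter of $K\in\T_2$, and let $0<\tau<1$. Let $L$ be the affine map that fixes the line $AB$ pointwise and multiplies the vectors orthogonal to it by $\sqrt{1-\tau}$. Then $AB$ is a dominant diameter of $L(K)$.
\end{lem}

\begin{proof}
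Put $e=(B-A)/D$. The tangent hyperplanes at $A$ and $B$ are orthogonal to $e$. Since the curvature is positive, there is $\mu_0>0$ such that
\[
\langle x-A,e\rangle\ge\mu_0|x-A|^2\quad\text{and}\quad\langle B-x,e\rangle\ge\mu_0|x-B|^2
\]
for all $x\in\partial K$. For $x,y\in\partial K$, write $S=\sigma(x)^2+\sigma(y)^2$. It follows that $|\langle y-x,e\rangle|\le D-\mu_0S$, and so
\[
|Lx-Ly|^2=(1-\tau)|x-y|^2+\tau\langle y-x,e\rangle^2\le D^2-\tau\mu_0DS .
\]
Therefore $D-|Lx-Ly|\ge\tau\mu_0S/2$. Since $\sigma(Lx)\le\sigma(x)$, this proves \eqref{eq:dom} for $L(K)$.
\end{proof}

\begin{lem}\label{lem:transverse}
If $AB$ is a dominant diameter, then its period-two orbit is hyperbolic. Every nondegenerate maximal switch is a transverse homoclinic orbit to this orbit, and it is isolated.
\end{lem}

\begin{proof}
By \eqref{eq:dom}, the second variation along $\mathbf a$ satisfies $H(\xi,\xi)\ge\mu\sum_i|\xi_i|^2$. Let $\xi$ be a bounded Jacobi field along $\mathbf a$, and let $\xi^m$ be its truncation to $|i|\le m$. Only the terms at the two ends contribute to $H(\xi^m,\xi^m)$, so this quantity is bounded independently of $m$. Hence $\xi\in\ell^2$. If $DT^2$ had an eigenvalue of modulus one at $(A,B)$, then the real or the imaginary part of an eigenvector would generate a bounded Jacobi field that is not in $\ell^2$. So the orbit is hyperbolic.

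Let $\mathbf z$ be a nondegenerate maximal switch. The point $(z_0,z_1)$ lies on the unstable and stable manifolds $W^u$ and $W^s$ of the periodic orbit, which have complementary dimensions. A vector tangent to both generates a Jacobi field that decays exponentially at both ends, and so the vector is zero. Thus the intersection is transverse.

By the stable manifold theorem, a forward orbit that stays sufficiently close to the periodic orbit lies in $W^s_{\rm loc}$, and a backward orbit that does so lies in $W^u_{\rm loc}$. Hence there are $m$ and $\rho>0$ such that every billiard path $\mathbf x$ with $\sup_i|x_i-z_i|\le\rho$ satisfies
\[
(x_0,x_1)\in T^m(W^u_{\rm loc})\cap T^{-m}(W^s_{\rm loc}).
\]
These embedded $C^1$ submanifolds meet transversely at $(z_0,z_1)$, so that point is isolated in their intersection. For small $\rho$ we conclude that $\mathbf x=\mathbf z$.
\end{proof}

We now describe the perturbations. Let $K\in\T_2$ have a dominant diameter $AB$, and fix a ball $\mathcal B$ containing $K$ in its interior. Let $Q_1,Q_2,\dots$ be a basis for the space of polynomial maps $\R^d\to\R^d$, and put
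\[
w(x)=|x-A|^2|x-B|^2 .
\]
Given positive numbers $\epsilon_k$, we define, for $t=(t_k)\in[-1,1]^{\mathbb N}$,
\begin{equation}\label{eq:family}
F_t=\id+\sum_{k=1}^\infty t_k\epsilon_k\,wQ_k,\qquad K_t=F_t(K).
\end{equation}
The cube $[-1,1]^{\mathbb N}$ carries the product of the uniform probability measures.

\begin{prop}\label{prop:perturb}
If $\sum_k\epsilon_k\|Q_k\|_{C^2(\mathcal B)}$ is sufficiently small, then each $K_t$ belongs to $\T_2$ and has dominant diameter $AB$. For almost every $t$, every maximal switch of $K_t$ is nondegenerate.
\end{prop}

\begin{proof}
The map $F_t$ is $C^2$ close to the identity on $\mathcal B$, so it is a diffeomorphism onto its image and $K_t\in\T_2$. Since $w\le D^2\sigma^2$ on $K$, we may assume that $|F_t(x)-x|\le\mu\sigma(x)^2/2$ on $K$. For $x,y\in\partial K$, put
\[
c_t(x,y)=D-|F_t(x)-F_t(y)|.
\]
Then \eqref{eq:dom} gives $c/2\le c_t\le3c/2$. The map $F_t$ is Lipschitz and fixes $A$ and $B$, so $AB$ is a dominant diameter of $K_t$. Moreover, the switches of $K_t$ are exactly the images under $F_t$ of the switches $\mathbf x$ of $K$, and their deficits are $\Phi_t(\mathbf x)=\sum_ic_t(x_i,x_{i+1})$.

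Since $F_t$ is affine in $t$ and the Euclidean norm is convex, $\Phi_t(\mathbf x)$ is concave in $t$. It is continuous in $t$ by dominated convergence. Therefore
\[
\beta(t)=\inf\{\Phi_t(\mathbf x):\mathbf x\text{ is a switch of }K\}
\]
is a finite, concave, upper semicontinuous function. A concave function of one variable has a second order Taylor expansion at almost every point. Let $e_k$ denote the $k$th coordinate vector. By Fubini's theorem, for almost every $t$ there are constants $C_1,C_2,\dots$ such that, for each $k$ and all sufficiently small $\tau$,
\begin{equation}\label{eq:second}
\beta(t+\tau e_k)+\beta(t-\tau e_k)\ge2\beta(t)-C_k\tau^2 .
\end{equation}
(The condition is measurable, since it is enough to test rational $\tau$.) Fix such a $t$, and let $\mathbf z$ be a switch of $K$ with $\Phi_t(\mathbf z)=\beta(t)$. We use $F_t$ to identify $\partial K$ with $\partial K_t$. In what follows, $u_i$, $\nu_i$, and $H$ refer to the billiard path $(F_t(z_i))$ in $K_t$.

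Let $\xi$ be finitely supported. Choose $C^2$ curves $x_i(s)$ in $\partial K$ with $x_i(0)=z_i$ and $x_i'(0)=\xi_i$, taking the curve to be constant when $\xi_i=0$. The difference
\[
R(s,\tau)=\Phi_{t+\tau e_k}(\mathbf x(s))-\Phi_{t+\tau e_k}(\mathbf z)
\]
is a finite sum, and it is $C^2$ near $(0,0)$. Since $R(0,\tau)=0$ and $\partial_sR(0,0)=0$, we have
\[
R(s,\tau)=\tfrac12H(\xi,\xi)s^2+\epsilon_k\Lambda_{Q_k}(\xi)\,s\tau+o(s^2+\tau^2).
\]
Here, for any $C^1$ map $Q:\mathcal B\to\R^d$, we write
\begin{equation}\label{eq:Lambda}
\Lambda_Q(\xi)=-\sum_i\Big(\big\langle D(wQ)(z_i)\xi_i,\nu_i\big\rangle+\big\langle (wQ)(z_i),\dot\nu_i\big\rangle\Big),
\end{equation}
where $\dot\nu_i$ is the derivative of $\nu_i$ with respect to $s$ at $s=0$. It is linear in $(\xi_{i-1},\xi_i,\xi_{i+1})$, with coefficients bounded uniformly in $i$. To obtain \eqref{eq:Lambda}, note that moving each vertex by a vector $v_i$ changes the length, to first order, by $\sum_i\langle v_i,\nu_i\rangle$.

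By the definition of $\beta$ and the concavity of $\Phi_t(\mathbf z)$ in $t$,
\begin{align*}
\beta(t+\tau e_k)+\beta(t-\tau e_k)
&\le\Phi_{t+\tau e_k}(\mathbf x(s))+\Phi_{t-\tau e_k}(\mathbf x(-s))\\
&\le2\beta(t)+R(s,\tau)+R(-s,-\tau).
\end{align*}
Comparing with \eqref{eq:second}, we see that the quadratic form
\[
H(\xi,\xi)s^2+2\epsilon_k\Lambda_{Q_k}(\xi)s\tau+C_k\tau^2
\]
in $(s,\tau)$ is nonnegative. Hence
\begin{equation}\label{eq:key}
\epsilon_k^2\,\Lambda_{Q_k}(\xi)^2\le C_k\,H(\xi,\xi),
\end{equation}
where $C_k$ does not depend on $\xi$.

On $K$ we have $|w|+|Dw|\le C\sigma$, and $\sum_i\sigma(z_i)^2<\infty$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:cont}
|\Lambda_Q(\xi)|\le C'\|Q\|_{C^1(\mathcal B)}\|\xi\|_{\ell^2}.
\end{equation}
So \eqref{eq:Lambda} and \eqref{eq:key} extend to all $\xi\in\ell^2$.

Now let $\xi\in\ell^2$ be a Jacobi field. Then $H(\xi,\xi)=0$, and \eqref{eq:key} shows that $\Lambda_Q(\xi)=0$ for all polynomial $Q$. Polynomials are dense in $C^1(\mathcal B)$, so by \eqref{eq:cont} the same is true for all smooth $Q$.

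Consider an index $j$ with $z_j\notin\{A,B\}$. By Lemma \ref{lem:switch}, applied to $K_t$, the sequence $\mathbf z$ visits $z_j$ only once. Its vertices accumulate only at $A$ and $B$, and $w(z_j)\ne0$. We can therefore choose a smooth $Q$ that vanishes near all the other vertices and satisfies
\[
w(x)Q(x)=\langle x-z_j,\xi_j\rangle\,\nu_j
\]
near $z_j$. For this choice, \eqref{eq:Lambda} reads $0=-|\xi_j|^2|\nu_j|^2$, and so $\xi_j=0$. Since the vertices are distinct, this applies to all but at most two indices $j$. Thus $\xi$ has two consecutive zero terms, and $\xi=0$.
\end{proof}

\section{Construction of exponentially many paths}

In this section tables are again only assumed to be strictly convex and $C^1$.

\begin{defn}
A convex body is \textit{robustly chaotic} if there are $\lambda>0$, an integer $m_0$, and a neighborhood of the body in the Hausdorff metric such that every table $K'$ in this neighborhood has the following properties:
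\begin{enumerate}
\item[(RC1)] $h(K')\ge\lambda$.
\item[(RC2)] For every $m\ge m_0$, the $m$th iterate of the billiard map of $K'$ has at least $e^{\lambda m}$ fixed points.
\item[(RC3)] For every $m\ge m_0$, any two points of $K'$ are joined by at least $e^{\lambda m}$ billiard paths with at most $m$ reflections.
\end{enumerate}
\end{defn}

By definition, the robustly chaotic bodies form an open set in the Hausdorff metric. We prove the following criterion.

\begin{thm}\label{thm:glue}
A table with a unique diameter and an isolated maximal switch is robustly chaotic.
\end{thm}

Let $K$ be such a table, and let $\mathbf z$ be the switch. After an even shift of indices we may assume that $z_0\notin\{A,B\}$. Fix $\rho>0$ as in the definition of an isolated switch, so small that
\begin{equation}\label{eq:rho}
4\rho<\sigma(z_0)\quad\text{and}\quad4\rho<\inf_i|z_{i+1}-z_i| .
\end{equation}
In particular, $\rho<D/4$.

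Place the origin in the interior of $K$. For a table $K'$ close to $K$, let $\pi:K\to K'$ be the homeomorphism that is linear on each segment from the origin and maps $\partial K$ radially onto $\partial K'$. The number $\eta=\max_K|\pi(x)-x|$ tends to zero as $K'\to K$ in the Hausdorff metric. For $x,y\in K$, put
\[
c'(x,y)=D-|\pi(x)-\pi(y)|,
\]
so that $|c'-c|\le2\eta$.

For an even integer $n$, consider the two blocks
\[
\alpha=(A,B),\qquad\zeta=(z_{-n},\dots,z_n).
\]
An \textit{$n$-word} is a finite or bi-infinite concatenation of copies of $\alpha$ and $\zeta$. For large $n$, both blocks begin near $A$ and end near $B$. By \eqref{eq:rho}, consecutive entries of an $n$-word are then more than $4\rho$ apart.

\begin{lem}\label{lem:interior}
The following holds for all sufficiently large even $n$, provided that $\eta\le n^{-2}$. Let $y_{-n},\dots,y_n$ be consecutive entries of an $n$-word, and let $x_{-n},\dots,x_n\in\partial K$ satisfy $|x_j-y_j|\le\rho$. Suppose that $\sum_{j=-n}^{n-1}c'(x_j,x_{j+1})$ is minimal among all such sequences with the same first and last points. Then $|x_0-y_0|<\rho$.
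\end{lem}

\begin{proof}
Otherwise there are counterexamples with $n\to\infty$, and along them $c'\to c$ uniformly. Pass to a subsequence for which the two sequences converge pointwise to bi-infinite sequences $\mathbf x$ and $\mathbf y$. Then $|x_j-y_j|\le\rho$ for all $j$, and $|x_0-y_0|=\rho$. If the distance from the index $0$ to the center of a block $\zeta$ remains bounded along a further subsequence, then $\mathbf y$ is a shift of $\mathbf z$. Otherwise $\mathbf y$ is a shift of $\mathbf a$.

Fix $m\ge1$. In each counterexample with $n\ge m$, replace $x_j$ by $y_j$ for $|j|<m$. Using minimality and passing to the limit, we get
\begin{equation}\label{eq:compare}
\sum_{j=-m}^{m-1}c(x_j,x_{j+1})\le\Phi(\mathbf y)+|x_{-m}-y_{-m}|+|x_m-y_m| .
\end{equation}
Thus $\Phi(\mathbf x)<\infty$, and at each end $\mathbf x$ is asymptotic to $(a_j)$ or to $(a_{j+1})$. Since $\rho<D/4$, it follows that $|x_j-y_j|\to0$ as $|j|\to\infty$. Now \eqref{eq:compare} gives $\Phi(\mathbf x)\le\Phi(\mathbf y)$.

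If $\mathbf y$ is a shift of $\mathbf a$, then $\Phi(\mathbf x)=0$, and so $\mathbf x=\mathbf y$. If $\mathbf y$ is a shift of $\mathbf z$, then after undoing the shift, $\mathbf x$ is a maximal switch within $\rho$ of $\mathbf z$, and again $\mathbf x=\mathbf y$. Both cases contradict $|x_0-y_0|=\rho$.
\end{proof}

To join two prescribed points we add unconstrained vertices at both ends. We also allow their number to take either parity, so that the path is not forced to make an extra switch. Let $X,Y\in K$, and let $y_0,\dots,y_M$ be an $n$-word that begins and ends with $2n$ copies of $\alpha$. An \textit{admissible chain} is a sequence
\[
X,\ x_{-p},\dots,x_{-1},\ x_0,\dots,x_M,\ x_{M+1},\dots,x_{M+p'},\ Y,
\]
where $p,p'\in\{n,n+1\}$, all $x_j$ lie on $\partial K$, and $|x_j-y_j|\le\rho$ for $0\le j\le M$. By compactness, the sum of $c'$ over consecutive pairs attains its minimum on the set of admissible chains.

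\begin{lem}\label{lem:ends}
For all sufficiently large even $n$, independently of $X$, $Y$, and the word, if $\eta\le n^{-2}$, then a minimizing admissible chain satisfies $|x_j-y_j|<\rho$ for $0\le j\le M$.
\end{lem}

\begin{proof}
For $n\le j\le M-n$ this follows from Lemma \ref{lem:interior}. We treat $0\le j<n$. The other end is handled in the same way, with $A$ and $B$ interchanged. Note that $y_j=a_j$ for $0\le j<4n$. Below, $o(1)$ denotes a quantity that tends to zero as $n\to\infty$, uniformly in all the other data.

Let $G_p(X)$ be the least sum of $c$ along a polygonal path from $X$ to $A$ with $p$ intermediate vertices on $\partial K$, and let $G=\inf_{p\ge0}G_p$. Then $G\le G_0\le D$. Appending $B,A$ to a path shows that $G_{p+2}\le G_p$. The functions $G_p$ are $1$-Lipschitz, so $\min\{G_n,G_{n+1}\}$ decreases to $G$ uniformly on $K$.

For $n\le m\le3n$, let $E_m$ be the sum of $c$ along the minimizing chain from $X$ to $x_m$. Replace this part of the chain by a path realizing $\min\{G_n(X),G_{n+1}(X)\}$, followed by $a_1,\dots,a_{m-1},x_m$. The result is admissible. Only $O(n)$ segments are involved, and $|c'-c|\le2n^{-2}$, so minimality gives
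\begin{equation}\label{eq:upper}
E_m\le G(X)+|x_m-a_m|+o(1).
\end{equation}

In particular, $E_{3n}\le2D$ for large $n$. Hence some chord between $x_{-p}$ and $x_{-1}$, and some chord between $x_n$ and $x_{3n}$, have deficit $O(1/n)$. By \eqref{eq:delta} and the constraint $|x_m-a_m|\le\rho$, there are indices $l<0$ and $n\le m\le3n$ such that $|x_l-A|=o(1)$ and $|x_m-a_m|=o(1)$. The part of the chain from $X$ to $x_l$ therefore contributes at least $G(X)-o(1)$ to $E_m$.

Suppose that $|x_j-a_j|=\rho$ for some $0\le j<n$. Then $\sigma(x_j)=\rho$, and $c(x_j,x_{j+1})\ge\delta(\rho)$ by \eqref{eq:delta}. Thus $E_m\ge G(X)+\delta(\rho)-o(1)$. For large $n$ this contradicts \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
Fix an even $n$ so large that both lemmas hold and $n^{-2}<\rho/2$. Let $K'$ be any table with $\eta\le n^{-2}$; this condition holds in a Hausdorff neighborhood of $K$. The two $n$-words
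\[
U=\zeta\alpha^n,\qquad V=\alpha^n\zeta
\]
have the same odd length $N=4n+1$. At the position where $U$ has the entry $z_0$, the word $V$ has the entry $A$ or $B$. By \eqref{eq:rho}, we have the following separation property: if $x$ and $x'$ are within $\rho$ of these two entries, then $|\pi(x)-\pi(x')|>\rho$.

For large $m$, write $m=kN+2l$ with $l\ge0$ and $k>m/N-2$. Given $W\in\{U,V\}^k$, let $\mathbf y$ be the $m$-periodic repetition of $W\alpha^l$. Minimize $\sum_{j=0}^{m-1}c'(x_j,x_{j+1})$ over the $m$-periodic sequences in $\partial K$ with $|x_j-y_j|\le\rho$ for all $j$. By Lemma \ref{lem:interior}, all of these inequalities are strict at a minimizer. Consecutive points $\pi(x_j)$ are more than $\rho$ apart, and each of them locally maximizes the sum of the distances to its two neighbors on $\partial K'$. So $(\pi(x_j))$ is a billiard path for $K'$.

By the separation property, the $2^k$ choices of $W$ give $2^k$ fixed points of $T^m$, and the orbits of any two of them are more than $\rho$ apart at some time between $0$ and $m-1$. These orbits lie in the compact invariant set of orbits all of whose chords have length at least $\rho$. Hence $h(K')\ge(\log2)/N$. This proves (RC1) and (RC2) for any $\lambda<(\log2)/N$.

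For (RC3), write the two given points as $\pi(X)$ and $\pi(Y)$. For $W\in\{U,V\}^k$, take a minimizing admissible chain for the word $\alpha^{2n}W\alpha^{2n}$, and apply $\pi$ to it. By Lemma \ref{lem:max}, each unconstrained vertex differs from its neighbors and obeys the reflection law. By Lemma \ref{lem:ends}, the constrained vertices obey it as well. We obtain a billiard path from $\pi(X)$ to $\pi(Y)$ with at most $kN+10n+2$ reflections.

This path and the number $p\in\{n,n+1\}$ together determine $W$, again by the separation property. So there are at least $2^{k-1}$ such paths. This proves (RC3) for any $\lambda<(\log2)/N$, with $m_0$ depending only on $n$ and $\lambda$.
\end{proof}

Theorem \ref{thm:glue} also gives a restriction that involves no genericity.

\begin{cor}
If a table $K$ has a unique diameter and $h(K)=0$, then there are uncountably many billiard paths homoclinic to its diameter.
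\end{cor}

\begin{proof}
A uniform limit of maximal switches is a maximal switch, by Fatou's lemma. So the maximal switches form a complete metric space under the supremum distance. This space is nonempty by Lemma \ref{lem:switch}, and it has no isolated points by Theorem \ref{thm:glue}. By Baire's theorem it is uncountable.
\end{proof}

\section{The Main Result: Generic Positive Entropy}

Let $\mathcal H$ be the set of tables in $\T_2$ that are robustly chaotic and have a hyperbolic orbit of period two with a transverse homoclinic orbit.

We use two standard facts about $C^1$ diffeomorphisms (see \cite[Chapter 6]{KH}). First, a hyperbolic periodic orbit with a transverse homoclinic orbit persists under perturbations that are $C^1$ small near the closure of the homoclinic orbit. Second, by the inclination lemma and the Smale--Birkhoff theorem, some iterate of such a map has a \textit{horseshoe}, that is, a compact hyperbolic invariant set on which it is conjugate to the full shift on two symbols.

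\begin{thm}\label{thm:main}
Let $d\ge2$. The set $\mathcal H$ is open in $\T_2$. Given $K\in\T_2$, a norm $\|\cdot\|$ on the space of polynomial maps $\R^d\to\R^d$, and $\epsilon>0$, there is a polynomial map $P$ with $\|P\|<\epsilon$ such that $\id+P$ is a diffeomorphism on a neighborhood of $K$ and
\[
(\id+P)(K)\in\mathcal H .
\]
In particular, for $2\le r\le\infty$, the set $\mathcal H\cap\T_r$ is $C^2$ open and $C^r$ dense in $\T_r$. Every table in this set has a horseshoe and positive topological entropy, and properties \textup{(RC1)--(RC3)} hold uniformly on a neighborhood of it in the Hausdorff metric.
\end{thm}

\begin{proof}
Robust chaos is an open condition in the Hausdorff metric, and hence in $\T_2$. The existence of a transverse homoclinic orbit is open in $\T_2$, because $T$ depends continuously on the table in the $C^1$ topology on compact sets. So $\mathcal H$ is open.

Let $K$, $\|\cdot\|$, and $\epsilon$ be given. All norms on the space of affine maps are equivalent. By Lemma \ref{lem:contract} we can therefore choose an invertible affine map $L$ with $\|L-\id\|<\epsilon/2$ such that $L(K)$ has a dominant diameter. Form the family \eqref{eq:family} for $L(K)$. Take the numbers $\epsilon_k$ so small that Proposition \ref{prop:perturb} applies and
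\[
\sum_k\epsilon_k\,\|(wQ_k)\circ L\|<\epsilon/2 .
\]

By Lemma \ref{lem:switch} and Proposition \ref{prop:perturb}, there is a $t$ for which $F_t(L(K))$ has a dominant diameter and a nondegenerate maximal switch. By Lemma \ref{lem:transverse}, this switch is isolated and is a transverse homoclinic orbit. Theorem \ref{thm:glue} now shows that $F_t(L(K))\in\mathcal H$.

The series defining $F_t$ converges in $C^2$, and $\mathcal H$ is open. Hence $F(L(K))\in\mathcal H$ for a sufficiently long partial sum $F$ of this series. The polynomial map $P=F\circ L-\id$ has the required properties.

For density in $\T_r$, we take $\|\cdot\|$ to be the $C^k$ norm on a ball containing $K$, where $k=r$ if $r$ is finite, and $k$ is arbitrary if $r=\infty$.
\end{proof}

\begin{cor}
Suppose that the boundary of $K\in\T_2$ is parametrized by a real-analytic embedding $f$ of the sphere, and that $f$ extends to a bounded holomorphic map on a complex neighborhood $\mathcal U$ of the sphere. Then $f$ can be approximated uniformly on $\mathcal U$ by analytic parametrizations of tables in $\mathcal H$.
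\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} with the supremum norm on a ball in $\mathbb C^d$ that contains $f(\mathcal U)$, and use the parametrization $f+P\circ f$.
\end{proof}

\end{document}
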